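\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmL}{Theorem}
\renewcommand{\thethmL}{\Alph{thmL}}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Arbitrary Hodge bundles and the Chen--Hacon theorem]{Arbitrary Hodge bundles, and the failure of the Chen--Hacon theorem in positive characteristic}
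\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every line bundle $L$ on a projective variety $Y$ in positive characteristic and every $m\geq 1$, we construct a smooth projective morphism $f\colon X\to Y$ such that $f_*\omega_{X/Y}^j\cong L^j$ for $1\leq j\leq m$.

It follows that Chen and Hacon's characterization of abelian varieties is false in every positive characteristic. No fixed number of plurigenera repairs it, even for non--uniruled varieties with ordinary Albanese variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over the complex numbers, two plurigenera and one Betti number are enough to recognize an abelian variety.

\begin{thm*}[Chen--Hacon \cite{CH01}]
Let $X$ be a smooth complex projective variety with $P_1(X)=P_2(X)=1$ and $b_1(X)=2\dim(X)$. Then $X$ is birational to an abelian variety.
\end{thm*}

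For surfaces, the same statement holds in every characteristic (\cite{BM26}, following \cite{Fer19}). In arbitrary dimension, Baudin \cite{Bau25} proved it when $\alb_X$ is separable and the space $S^0(X,\omega_X)$ of Frobenius stable canonical forms is non--zero. He also obtained a version for varieties of maximal Albanese dimension whose Albanese variety has no supersingular factor. These results are effective forms of theorems of Hacon, Patakfalvi and Zhang (\cite{HP16,HPZ19}).

We show that the Chen--Hacon theorem itself does not extend to any positive characteristic.

\begin{thmL}\label{A}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $m\geq1$. For every sufficiently large $n$, there is a smooth projective variety $X$ of dimension $n$ over $k$ such that:
\begin{itemize}
\item $P_1(X)=P_2(X)=\dots=P_m(X)=1$;
\item $b_1(X)=2n$, and $\Alb(X)$ is ordinary;
\item $\alb_X$ is not surjective, so $X$ is not birational to an abelian variety.
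\end{itemize}
One can further require either that $\alb_X$ is smooth onto its image, or that $X$ is not uniruled and $\alb_X$ is generically smooth onto its image.
\end{thmL}

\begin{rem*}\leavevmode
\begin{itemize}
\item In particular, the hypothesis $S^0(X,\omega_X)\neq0$ in \cite[Theorem A]{Bau25} cannot be replaced by $P_1(X)\neq0$ together with the ordinarity of $\Alb(X)$.
\item If one uses $h^1(X,\cO_X)$ in place of $b_1(X)/2$, there are counterexamples among surfaces when $p\leq5$ (\cite{BM26}). They rely on a non--reduced Picard scheme, and have $b_1(X)<2\dim(X)$.
\item Our dimension grows with $p$ and $m$. We do not decide whether $\kappa(X)=0$ forces $\alb_X$ to be surjective, as it does in characteristic zero (\cite{Kaw81}).
\end{itemize}
\end{rem*}

The reason behind Theorem \ref{A} is much more general. In any bounded range of degrees, the direct images of the relative pluricanonical sheaves of a smooth family can be the powers of an arbitrary line bundle.

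\begin{thmL}\label{B}
Let $Y$ be a projective variety over $k$, let $L$ be any line bundle on $Y$, and let $m\geq1$. There is a smooth projective morphism $f\colon X\to Y$ with connected fibers such that
\[ f_*\omega_{X/Y}^j\cong L^j\qquad\text{for all } 1\leq j\leq m. \]
Its fibers satisfy $P_1=\dots=P_m=1$ and $b_1=0$, and their dimension depends only on $p$, $m$ and $\dim(Y)$.
\end{thmL}

\begin{rem*}\leavevmode
\begin{itemize}
\item In characteristic zero, $L$ would have to be nef (\cite{Fuj78}; see \cite{Vie83} for higher powers). In characteristic $p$, the sheaves $f_*\omega_{X/Y}^j$ of a smooth canonically polarized family are nef for $j$ large and divisible (\cite{Pat14}).
\item The closest earlier examples are of two kinds. Moret-Bailly \cite{MB81} found semistable genus two fibrations over $\bP^1$ with Hodge bundle $\cO(p)\oplus\cO(-1)$. This bundle is not nef, but it has a positive summand and positive degree. For Raynaud's surfaces \cite{Ray78}, none of the sheaves $f_*\omega^j_{X/Y}$ is nef (see \cite{CEKZ21}), but every fiber is singular.
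\end{itemize}
\end{rem*}

As a consequence, the first plurigenera put no restriction on the Albanese morphism.

\begin{thmL}\label{C}
Let $m\geq1$.
\begin{enumerate}
\item For every smooth projective variety $Y$ over $k$, there is a smooth projective morphism $f\colon X\to Y$ with connected fibers such that $P_1(X)=\dots=P_m(X)=1$ and $\alb_X=\alb_Y\circ f$.
\item For every line bundle $L$ on an abelian variety $A$ over $k$, there is a smooth projective variety $X$ with smooth Albanese morphism $a\colon X\to A$ such that $a_*\omega_X^j\cong L^j$ for $1\leq j\leq m$.
\end{enumerate}
\end{thmL}

\begin{rem*}
In characteristic zero, $P_1(X)=P_2(X)=1$ implies that $\alb_X$ is surjective with connected fibers (\cite{Jia11}). By (a), both conclusions fail here. Taking $L$ anti--ample in (b) shows that generic vanishing fails for $a_*\omega_X^j$, with $a$ smooth, on every non--zero abelian variety. For $j=1$, the first counterexamples to generic vanishing are in \cite{HK15,Fil18}.
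\end{rem*}

The fibers we construct for Theorem \ref{B} are uniruled. Over a curve, we can avoid this by allowing finitely many singular fibers.

\begin{thmL}\label{D}
Let $L$ be a line bundle of even degree on a smooth projective curve $C$ over $k$, and let $m\geq1$. There is a smooth projective variety $X$, of dimension depending only on $p$ and $m$, and a morphism $f\colon X\to C$ such that $f_*\omega^j_{X/C}\cong L^j$ for $0\leq j\leq m$. The general fiber of $f$ is smooth, is not uniruled and has $b_1=0$.
\end{thmL}

\subsection{Ideas of the proof}

Fix a power $q$ of $p$ which is large compared with $m$. The construction has three steps.

\begin{enumerate}
\item[(1)] \emph{Find a fibration over $\bP^1$ whose fibers are all very singular, but which has few pluricanonical forms.} Locally it is given by $t=y^q+ux^q$, where $x,y,u$ are coordinates. Equations of this kind go back to Raynaud \cite{Ray78} and to the wild hypersurface bundles of \cite{MS03}; higher powers of $p$ are used in \cite{GZZ22}. Normally, monomials in $x$ and $y$ would produce many forms. We prevent this by letting $x$ transform under a finite group of large exponent, and $y$ under an $\alpha_q$--torsor over an abelian variety.

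\item[(2)] \emph{Twist it by a tame cyclic cover of $\bP^1$.} Such a twist lowers the degree of the Hodge bundle globally, and the new degenerate fibers usually compensate for this. Here every fiber has log canonical threshold at most $2/q$, and no compensation occurs in degrees $j\leq m$. We obtain $g\colon G\to\bP^1$ with $g_*\omega_G^j\cong\cO(-3j)$.

\item[(3)] \emph{Transfer this negativity to a smooth family.} We take hypersurfaces in the product of $G$ with a Moret-Bailly family. Their linear system has a discriminant of large codimension, so it contains complete families of smooth members.
\end{enumerate}

\subsection{Notations}
\begin{itemize}
\item Everything is defined over an algebraically closed field $k$ of characteristic $p>0$. Varieties are integral, and $L^j$ means $L^{\otimes j}$.
\item We fix $m\geq1$, a power $q=p^e\geq5m$, a prime number $\ell>2mq$ and a primitive $\ell$--th root of unity $\zeta\in k$. We set $N=(\ell-1)(p-1)$, which is even.
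\item For $V$ smooth and projective, $P_j(V)=h^0(V,\omega_V^j)$ and $H^1(V)=H^1_{\text{\'et}}(V,\bQ_\ell)$. The dimension $b_1(V)$ of the latter is $2\dim\Alb(V)$. It does not change under finite purely inseparable extensions of the function field.
\item Uniruled means possibly inseparably uniruled. Among projective varieties, being non--uniruled passes to products, generically finite covers and finite \'etale quotients. It also passes from the base and the general fibers of a fibration to its total space.
\end{itemize}

\section{Preliminaries}

\subsection{Pluricanonical forms and toroidal singularities}

Let $K$ be a function field over $k$, let $v$ be a divisorial valuation of $K$ with value group $\bZ$, and let $\Phi\neq0$ be a rational $j$--canonical form. We set
\[ A_v(\Phi)=\ord_v(\Phi)+j. \]
This quantity is additive in products. If $j\geq1$ and $\Phi$ is regular at $v$, then $A_v(\Phi)>0$. The converse holds for $j=1$. A regular form on a smooth variety is regular at every divisorial valuation with center on that variety.

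\begin{lem}\label{tame}
Let $K'=K(\beta)$ with $\beta^\ell\in K$. Let $w$ be a divisorial valuation of $K'$ lying over $v$, with ramification index $\epsilon$. Then $A_w(\Phi)=\epsilon A_v(\Phi)$.
\end{lem}
\begin{proof}
The extension is tame, so $\ord_w(\Phi)=\epsilon\ord_v(\Phi)+j(\epsilon-1)$ by the Hurwitz formula.
\end{proof}

\begin{lem}\label{canonical}
Let $h\neq0$ be a regular function on a smooth variety $U$. Then $V=\{z_1z_2=h\}\subseteq\bA^2\times U$ is normal and Gorenstein, with canonical singularities.
\end{lem}
\begin{proof}
The hypersurface $V$ is smooth outside $\{z_1=z_2=h=0\}$, which has codimension two. Hence it is normal and Gorenstein. Let $v$ be a divisorial valuation centered in this locus. The image of its center is a proper subvariety of $U$, so near its generic point there are \'etale coordinates $w_1,\dots,w_s$ on $U$ with $v(w_1)>0$. The sheaf $\omega_V$ is generated there by
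\[ w_1\cdot\frac{dz_1}{z_1}\wedge\frac{dw_1}{w_1}\wedge dw_2\wedge\dots\wedge dw_s. \]
A wedge product of logarithmic $1$--forms has at most a simple pole at $v$, so this generator is regular at $v$.
\end{proof}

A pair $(V,\Delta)$ is \emph{toroidal} if it is \'etale locally isomorphic to a normal toric variety with its boundary. We use the following case of Nizio\l's theorem on log regular schemes.

\begin{thm}[{\cite[Theorem 5.10]{Niz06}}]\label{resolution}
A toroidal pair $(V,\Delta)$ admits a log blow-up $V'\to V$ such that $V'$ is smooth and the preimage of $\Delta$ has normal crossings support.
\end{thm}

A log blow-up is projective, is an isomorphism over $V\setminus\Delta$, and is \'etale locally the pullback of a toric blow-up. The theorem applies to the normalization of $\{\beta^\ell=h\}$ and to $\{z_1z_2=h\}$, whenever the divisor of $h$ has normal crossings support on a smooth variety. Indeed, after absorbing a unit, these equations are \'etale locally binomial.

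\subsection{Three auxiliary varieties}

\begin{lem}\label{abelian}
There is an abelian variety $B$ with an automorphism $\sigma$ of order $\ell$ such that:
\begin{enumerate}
\item $\sigma$ has no non--zero invariants in $H^1(B)$, and acts non--trivially on $H^0(B,\omega_B)$;
\item there is a cover of $B$ by $\sigma$--stable affine opens $B_i$, a \v{C}ech cocycle $(u_{ii'})$ of $\cO_B$ and functions $u_i\in\cO(B_i)$ with
\[ u_{ii'}^q=u_i-u_{i'},\qquad \sigma^*u_{ii'}=\zeta^{-1}u_{ii'},\qquad\sigma^*u_i=\zeta^{-q}u_i, \]
such that the forms $du_i$ vanish nowhere.
\end{enumerate}
\end{lem}
\begin{proof}
Let $D$ be the smooth projective model of $y^2+y=x^\ell$, with the automorphism $\sigma^*x=\zeta x$, and let $B$ be its Jacobian. Put $I=\{1,\dots,(\ell-1)/2\}$. The forms $x^{a-1}dx/(2y+1)$ with $a\in I$ are a basis of $H^0(D,\Omega^1_D)$, with eigenvalues $\zeta^a$. The product of these eigenvalues is $\zeta^{(\ell^2-1)/8}\neq1$. Since $D/\sigma\cong\bP^1$, this proves (a).

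By duality, $H^1(D,\cO_D)=H^1(B,\cO_B)$ has a basis $(\xi_a)_{a\in I}$ with eigenvalues $\zeta^{-a}$. Hence every non--trivial $\ell$--th root of unity occurs exactly once in $H^1_{\mathrm{dR}}(D)$. The kernel of the Frobenius on $H^1_{\mathrm{dR}}(D)$ is $H^0(D,\Omega^1_D)$, so the Frobenius $F$ of $H^1(D,\cO_D)$ factors as a $p$--linear injection into $H^1_{\mathrm{dR}}(D)$ followed by the projection. The injection sends $\xi_a$ to an eigenvector with eigenvalue $\zeta^{-pa}$. Thus $F\xi_a$ is a non--zero multiple of $\xi_{pa}$ if $pa\in I$ modulo $\ell$, and is zero otherwise.

Since $\ell>2q$, there is an integer $a$ with $\ell/2<qa<\ell$. Then $a,pa,\dots,p^{e-1}a$ lie in $I$, while $qa$ does not. Therefore
\[ F^{e-1}\xi_a\neq0,\qquad F^e\xi_a=0. \]
Replace $\sigma$ by a power so that $\xi_a$ has eigenvalue $\zeta^{-1}$. The \v{C}ech complex of a $\sigma$--stable affine cover splits into eigenspaces, so we can choose a cocycle $(u_{ii'})$ representing $\xi_a$ and functions $u_i$ satisfying the three equations.

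The $du_i$ glue to a global $1$--form. If it were zero, we would have $u_i=c_i^p$ with $c_i\in\cO(B_i)$. Then $u_{ii'}^{q/p}=c_i-c_{i'}$, contradicting $F^{e-1}\xi_a\neq0$. Finally, a non--zero global $1$--form on an abelian variety vanishes nowhere.
\end{proof}

Choose $\psi\in k^\times$ such that the Dwork hypersurface
\[ T=\{z_0^\ell+\dots+z_{\ell-1}^\ell+\psi z_0\cdots z_{\ell-1}=0\}\subseteq\bP^{\ell-1} \]
is smooth. Write $T^\circ=\{z_0\neq0\}$ and $x_a=z_a/z_0$. The group
\[ \Gamma=\{(\gamma_1,\dots,\gamma_{\ell-1})\in\mu_\ell^{\ell-1}\mid \gamma_1\cdots\gamma_{\ell-1}=1\}\cong(\bZ/\ell)^{\ell-2} \]
acts on $T$ by $\gamma^*x_a=\gamma_ax_a$.

\begin{lem}\label{dwork}\leavevmode
\begin{enumerate}
\item The sheaf $\omega_T$ has a $\Gamma$--invariant generator $\Omega_T$. Moreover $b_1(T)=0$ and $T$ is not uniruled.
\item The element $\tau=(\zeta,\zeta^2,\dots,\zeta^{\ell-1})\in\Gamma$ generates a group acting freely on $T$.
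\item Let $0\leq n<\ell-1$. The monomials of degree at most $n$ in $x_1,\dots,x_{\ell-1}$ are a basis of the space of functions on $T^\circ$ with a pole of order at most $n$ along $z_0=0$. The $\Gamma$--invariants of this space are the constants.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The residue form is invariant since $\prod\gamma_a=1$, and $b_1(T)=0$ by the Lefschetz theorem. As $\ell>p$, the coefficient of $(z_0\cdots z_{\ell-1})^{p-1}$ in the $(p-1)$--th power of the equation is $\psi^{p-1}\neq0$. So the Frobenius is bijective on $H^{\dim T}(T,\cO_T)$. By the main theorem of \cite{PZ21}, a smooth projective variety with this property and trivial canonical bundle is not uniruled.

(b) The fixed points of a non--trivial power of $\tau$ in $\bP^{\ell-1}$ are the coordinate points, which do not lie on $T$.

(c) The first statement says that $H^0(\bP^{\ell-1},\cO(n))\cong H^0(T,\cO(n))$. A monomial is invariant exactly when its $\ell-1$ exponents are congruent modulo $\ell$. In degree less than $\ell-1$, they must all be zero.
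\end{proof}

The last ingredient is a twist of the families of Moret-Bailly \cite{MB81}, which were studied over $\bP^r$ in \cite{RS22}.

\begin{lem}\label{MB}
For every $r\geq1$, there is a smooth projective morphism $\pi\colon M_r\to\bP^r$ with $\omega_{M_r/\bP^r}\cong\pi^*\cO(N)$, whose fibers are connected, are not uniruled and have $b_1=0$.
\end{lem}
\begin{proof}
Let $E$ be a supersingular elliptic curve, so that $\alpha_p^{r+1}\subseteq E^{r+1}$. The inclusion $\cO(-1)\subseteq\cO^{r+1}$ defines a subgroup scheme of $\alpha_p^{r+1}\times\bP^r$, namely the kernel of the relative Frobenius from the total space of $\cO(-1)$ to that of $\cO(-p)$. Let $\cA$ be the quotient of $E^{r+1}\times\bP^r$ by this subgroup. This isogeny gives an exact sequence
\[ 0\to\cO(-1)\to\cO^{r+1}\to\Lie(\cA)\to\cO(-p)\to0, \]
so $\omega_{\cA/\bP^r}$ is the pullback of $\cO(p-1)$.

The companion matrix of the $\ell$--th cyclotomic polynomial acts on the fiber product $\cA^{\ell-1}$. It has determinant $1$, and $1$ is not an eigenvalue. Hence it preserves relative canonical forms and has no invariants in the $H^1$ of a fiber. Take $M_r=(\cA^{\ell-1}\times T)/(\bZ/\ell)$, where the generator acts by this matrix and by $\tau$. The action is free, and the claims follow from Lemma \ref{dwork}.
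\end{proof}

\section{The main theorems}

\subsection{A wild fibration with few pluricanonical forms}

\begin{prop}\label{wild}
There is a smooth projective variety $P$, a surjective morphism $t\colon P\to\bP^1$ with generic fiber $P_\eta$, and a rational canonical form $\Omega\neq0$ on $P$, such that:
\begin{enumerate}
\item\label{w:pole} $\dv(\Omega)+\frac2q\,t^*[\infty]\geq0$;
\item\label{w:val} for every $a\in\bP^1(k)$, there is a divisorial valuation $v$ of $k(P)$ with $v|_{k(t)}=q\ord_a$ and $A_v(\Omega)\leq2$;
\item\label{w:nc} for every finite set $\Lambda\subseteq\bP^1(k)$, there is a blow-up of $P$ along smooth centers lying over $\Lambda$, after which the fibers over $\Lambda$ have normal crossings support;
\item\label{w:insep} $k(P)$ is finite and purely inseparable over $k(Q)(t)$, for a non--uniruled smooth projective variety $Q$ with $b_1(Q)=0$;
\item\label{w:forms} $H^0(P_\eta,\omega_P^j)=k(t)\cdot\Omega^j$ for $0\leq j\leq m$.
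\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{Construction of $P$, and proof of \eqref{w:pole} and \eqref{w:insep}.}

Write $x=x_1$, and let $\widetilde T$ be the blow-up of $T$ along the smooth subvariety $z_0=z_1=0$. Then $x\colon\widetilde T\to\bP^1$ is a morphism. Its fibers over $0$ and $\infty$ are smooth Fermat hypersurfaces.

Let $S=B\times B\times T^{\ell-2}$. An element $\gamma\in\Gamma$ with $\gamma_1=\zeta^a$ acts on $B\times B$ by $(\sigma^a,\sigma^{-a})$. We let $\Gamma$ act on $T^{\ell-2}$ through any isomorphism $\Gamma\cong\langle\tau\rangle^{\ell-2}$. The resulting action on $S$ is free and preserves a generator $\Omega_S$ of $\omega_S$. Pull back the data of Lemma \ref{abelian} from the first factor, obtaining opens $S_i$ and functions $u_i$, $u_{ii'}$. The functions $u_{ii'}x$ and $u_ix^q$ are $\Gamma$--invariant.

Define a $\bP^1$--bundle $R\to\widetilde T\times S$ as follows. It has an affine fiber coordinate $y_i$ over $\{x\neq\infty\}\times S_i$, and $\theta_i=y_i/x$ over $\{x\neq0\}\times S_i$. These are glued by
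\[ y_{i'}=y_i+u_{ii'}x,\qquad \theta_{i'}=\theta_i+u_{ii'}. \]
The transition maps are affine, so there is a section at infinity $\Sigma\subseteq R$. Let $R_\infty\subseteq R$ be the divisor $x=\infty$. The group $\Gamma$ acts freely on $R$, fixing each $y_i$. Set
\[ t=y_i^q+u_ix^q,\qquad \Omega=dy_i\wedge\Omega_T\wedge\Omega_S. \]
Both are independent of $i$ and $\Gamma$--invariant. The polar divisor of $t$ is $q(\Sigma+R_\infty)$, and that of $\Omega$ is $2\Sigma+R_\infty$.

The function $1/t$ is regular near $\Sigma$. Near $R_\infty\setminus\Sigma$, put $x'=1/x$ and $h=\theta_i^q+u_i$, so that
\[ t=h/x'^q,\qquad \Omega=x'^{-1}\,d\theta_i\wedge\Omega_T\wedge\Omega_S. \]
Since $dh=du_i$, the functions $h$ and $x'$ are part of a system of \'etale coordinates. The indeterminacy of $t$ is therefore resolved by $q$ successive blow-ups of the reduced indeterminacy locus, which is smooth and $\Gamma$--stable at each stage. Call the result $\widehat P$. The $n$--th exceptional divisor $E_n$ is given by $x'=0$ in the chart with coordinates $(h/x'^n,x')$, and
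\begin{equation}\label{orders}
\ord_{E_n}(\Omega)=n-1\geq0.
\end{equation}
Set $P=\widehat P/\Gamma$. The quotient map is \'etale, and \eqref{w:pole} follows from \eqref{orders} and the description of the polar divisors.

Let $Q=(T\times S)/\Gamma$. It is not uniruled and has $b_1(Q)=0$, by Lemmas \ref{abelian} and \ref{dwork}. We have $k(P)=k(Q)(y_i)$ and $y_i^q=t-u_ix^q\in k(Q)(t)$. This gives \eqref{w:insep}.

\medskip\noindent
\textbf{Step 2:} \emph{Proof of \eqref{w:val} and \eqref{w:nc}.}

It is enough to work $\Gamma$--equivariantly on $\widehat P$. The fiber over $\infty$ is supported on the normal crossings divisor $\Sigma+R_\infty+E_1+\dots+E_{q-1}$. The valuation $v=\ord_\Sigma$ satisfies $v(1/t)=q$ and $A_v(\Omega)=-1$.

Let $a\in k$. The morphism $t$ is smooth at the points of $E_q$ over $a$, since $t$ is a coordinate there. At the other points of the fiber, $dt=x^qdu_i$. So the fiber is singular only along the smooth, $\Gamma$--stable, codimension two subvariety $\{x=0,\ y_i=a^{1/q}\}$. Blow it up. In the chart $y_i-a^{1/q}=wx$, we have
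\[ t-a=x^q(w^q+u_i). \]
The strict transform of the fiber lies in this chart. It is smooth and transversal to the exceptional divisor, because $d(w^q+u_i)=du_i$. The exceptional divisor gives a valuation with $v(t-a)=q$ and $A_v(\Omega)=2$.

\medskip\noindent
\textbf{Step 3:} \emph{Proof of \eqref{w:forms}.}

Put $K=k(t)$ and $n=j(q-1)$, so that $n<\ell-1$. By \eqref{w:pole}, $\Omega$ is regular on the generic fiber. Let $\phi\Omega^j$ be a $\Gamma$--invariant form which is regular on $\widehat P_\eta$. We must show that $\phi\in K$.

The part of $\widehat P_\eta$ over $T^\circ\times S_i$ is the finite cover of $(T^\circ\times S_i)_K$ given by $y_i^q=t-u_ix^q$, and $\Omega$ is a generator there. Since $y_i=x\theta_i$, we can write uniquely
\[ \phi=\sum_{a=0}^{q-1}c_{i,a}\,\theta_i^a,\qquad c_{i,a}\in\cO(T^\circ)\otimes\cO(S_i)\otimes K. \]

Let $T_\infty=\{z_0=0\}\subseteq T$. The function $x'$ is a uniformizer along $E_q$. The residue field of $E_q$ is generated over $k(T_\infty\times S)(t)$ by $\theta_i$, which satisfies $\theta_i^q=-u_i$ there. This extension has degree $q$, because $du_i\neq0$. Consequently
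\[ \ord_{E_q}(\phi)=\min_a\ \ord_{T_\infty}(c_{i,a}). \]
The divisor $E_q$ dominates $\bP^1$, so $\ord_{E_q}(\phi)\geq-n$ by \eqref{orders}. By Lemma \ref{dwork}(c), we obtain
\[ \phi=\sum_{\mathfrak m}\mathfrak m\cdot\phi_{\mathfrak m,i}(\theta_i). \]
Here $\mathfrak m$ runs over the monomials of degree at most $n$ in $x_1,\dots,x_{\ell-1}$, and $\phi_{\mathfrak m,i}$ is a polynomial of degree less than $q$ with coefficients in $\cO(S_i)\otimes K$.

The elements $\mathfrak m\theta_i^a$ with $a<q$ are linearly independent over $k(S)(t)$, and the substitution $\theta_{i'}=\theta_i+u_{ii'}$ preserves degrees. Hence, as polynomials in $\theta_i$,
\[ \phi_{\mathfrak m,i'}(\theta_i+u_{ii'})=\phi_{\mathfrak m,i}(\theta_i). \]
Now consider the $\alpha_q$--torsor $S'\to S$ obtained by gluing the schemes $\{\theta_i^q+u_i=0\}\subseteq S_i\times\bA^1$ by the same rule. Its structure sheaf is free over $S_i$ with basis $1,\theta_i,\dots,\theta_i^{q-1}$. For each $\mathfrak m$, the polynomials $\phi_{\mathfrak m,i}$ thus define a global function on $S'_K$. But $S'$ is projective and connected, and it is smooth since $du_i$ vanishes nowhere. So this function is constant.

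We have shown that $\phi$ is a $K$--linear combination of the monomials $\mathfrak m$. As $\phi$ is $\Gamma$--invariant, Lemma \ref{dwork}(c) gives $\phi\in K$.
\end{proof}

\subsection{Negative direct images on the projective line}

\begin{prop}\label{negative}
For every integer $\lambda\geq0$, there is a smooth projective variety $G$ and a morphism $g\colon G\to\bP^1$ such that
\[ g_*\omega_G^j\cong\cO(-j(\lambda+2))\qquad\text{for }0\leq j\leq m. \]
The variety $G$ is not uniruled, $b_1(G)=0$, and $\dim(G)$ does not depend on $\lambda$. The fibers of $g$ over $0$ and $\infty$ have normal crossings support.
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{Construction of $G$.}

Let $\rho=\lceil2\ell/q\rceil$, which is less than $\ell$. Choose a squarefree polynomial $b\in k[t]$ of degree $\ell(\lambda+2)-\rho$. Set $n_\infty=\lambda+2$, and $n_a=0$ for $a\in k$. Then for every $a\in\bP^1(k)$,
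\begin{equation}\label{delta}
\frac1\ell\ord_a(b)=-n_a+\delta_a,\qquad\text{with }\ 0\leq\delta_a\leq\frac3q\ \text{ and }\ \delta_\infty\geq\frac2q.
\end{equation}
Let $C'\to\bP^1$ be the cyclic cover $\beta^\ell=b(t)$. It has more than two branch points, so $C'$ has positive genus.

Let $\Lambda$ consist of $0$, $\infty$ and the roots of $b$. Replace the variety $P$ of Proposition \ref{wild} by the blow-up in \eqref{w:nc}; this preserves \eqref{w:pole}, \eqref{w:val}, \eqref{w:insep} and \eqref{w:forms}. By \eqref{w:insep}, $k(P)\otimes_{k(t)}k(C')=k(P)(\beta)$ is a field. Let $P'$ be the normalization of $P$ in it.

Let $Z=B\times T$, and let $\Omega_Z$ generate $\omega_Z$. The automorphism $(\sigma,\tau)$ generates a free action of $\bZ/\ell$ on $Z$, and multiplies $\Omega_Z$ by a root of unity $\nu\neq1$. Let it act on $P'$ by $\beta\mapsto\nu^{-1}\beta$. Then
\[ \Psi=\beta\cdot\Omega\wedge\Omega_Z \]
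is an invariant rational canonical form on $P'\times Z$.

The quotient $(P'\times Z)/(\bZ/\ell)$ is toroidal with boundary the preimage of $\Lambda$, since $P'$ is toroidal and the action is free. Let $G$ be a resolution as in Theorem \ref{resolution}. Base change gives an \'etale $\bZ/\ell$--cover $\widetilde G\to G$, with $\widetilde G$ birational to $P'\times Z$. Pluricanonical forms on open subsets of $G$ are the invariant forms on their preimages in $\widetilde G$.

By \eqref{w:insep}, $k(G)$ is purely inseparable over the function field of
\[ Q\times\big((C'\times Z)/(\bZ/\ell)\big). \]
This smooth projective variety is not uniruled. It has $b_1=0$, since neither $H^1(C')$ nor $H^1(Z)$ has invariants. The same then holds for $G$.

\medskip\noindent
\textbf{Step 2:} \emph{Computation of the direct images.}

The generic fiber of $\widetilde G\to\bP^1$ is $(P_\eta\otimes_{k(t)}k(C'))\times Z$. By \eqref{w:forms}, the space of sections of $\omega_{\widetilde G}^j$ on it is $k(C')\Psi^j$, whose invariant part is $k(t)\Psi^j$. This settles the case $j=0$. For $1\leq j\leq m$, it suffices to prove the following for $\phi\in k(t)^\times$ and $a\in\bP^1(k)$:
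\begin{equation}\label{claim}
\phi\Psi^j\text{ is regular near }g^{-1}(a)\iff\ord_a(\phi)\geq jn_a.
\end{equation}

Let $w$ be a divisorial valuation of $k(\widetilde G)=k(P\times Z)(\beta)$ centered over $a$. It lies over a divisorial valuation $v$ of $k(P\times Z)$, with some ramification index $\epsilon$. Write $v|_{k(t)}=c\ord_a$ with $c>0$. By Lemma \ref{tame} and \eqref{delta},
\begin{equation}\label{formula}
\frac1\epsilon A_w(\phi\Psi^j)=c\big(\ord_a(\phi)-jn_a\big)+j\big(c\,\delta_a+A_v(\Omega\wedge\Omega_Z)\big).
\end{equation}

Since $P\times Z$ is smooth, \eqref{w:pole} gives $A_v(\Omega\wedge\Omega_Z)>0$ if $a\neq\infty$, and $A_v(\Omega\wedge\Omega_Z)>-2c/q$ if $a=\infty$. In both cases, the last term of \eqref{formula} is positive by \eqref{delta}. So if $\ord_a(\phi_0)=n_a$, then $A_w(\phi_0\Psi)>0$ for every such $w$, and the canonical form $\phi_0\Psi$ is regular near $g^{-1}(a)$. Taking its $j$--th power proves the implication from right to left in \eqref{claim}.

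Conversely, assume that $\phi\Psi^j$ is regular near $g^{-1}(a)$. Take the divisor given by \eqref{w:val}, let $v$ be the valuation of its product with $Z$, and let $w$ lie over $v$. Then $c=q$ and $A_v(\Omega\wedge\Omega_Z)\leq2$. Since $\widetilde G$ is smooth, $A_w(\phi\Psi^j)>0$. Thus \eqref{formula} yields
\[ \ord_a(\phi)-jn_a>-j\Big(\delta_a+\frac2q\Big)\geq-\frac{5m}{q}\geq-1. \]
The left--hand side is an integer, so it is non--negative.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{B}]
Let $d=\dim(Y)$. We take the prime $\ell$ to be at least $2d+4$, so that $r=N-2$ satisfies $r\geq2d+1$. Let $g\colon G\to\bP^1$ be given by Proposition \ref{negative} with $\lambda=1$.

Choose a very ample line bundle $H'$ on $Y$ such that $H=H'^N\otimes L^{-1}$ is also very ample. Each of them is generated by $d+1$ sections. In particular, $H'$ is the pullback of $\cO(1)$ by a morphism $Y\to\bP^r$. Let $X^+\to Y$ be the pullback of $M_r$ by this morphism. Then $\omega_{X^+/Y}$ is the pullback of $H'^N$. It is therefore enough to construct a family $X^-\to Y$ as in the theorem for the line bundle $H^{-1}$, and to take $X=X^+\times_YX^-$.

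Let $s_0,\dots,s_d$ generate $H$, and let $z_0,\dots,z_r$ be coordinates on $\bP^r$. Consider the sections
\[ \Phi_0=\sum_{a=0}^ds_az_a,\qquad\Phi_1=\sum_{a=0}^ds_az_{d+1+a} \]
of $H\boxtimes\cO(1)$. At every point of $Y$, they are linearly independent linear forms on $\bP^r$. Define
\[ W=\{t_0\Phi_1=t_1\Phi_0\}\subseteq Y\times\bP^r\times\bP^1, \]
and let $X^-\subseteq Y\times M_r\times G$ be the preimage of $W$.

The projection $W\to Y\times\bP^1$ is a $\bP^{r-1}$--bundle. Hence $W\times_{\bP^1}G$ is a $\bP^{r-1}$--bundle over $Y\times G$, and $X^-\to W\times_{\bP^1}G$ is a base change of $M_r\to\bP^r$. It follows that $X^-\to Y$ is smooth and projective. Its fibers are connected with $b_1=0$, since this holds for $G$, for $\bP^{r-1}$ and for the fibers of $M_r$.

The sheaf $\omega_{M_r}$ is the pullback of $\cO(N-r-1)=\cO(1)$. By adjunction,
\[ \omega_{X^-/Y}\cong\big(H\boxtimes\pi^*\cO(2)\boxtimes(\omega_G\otimes g^*\cO(1))\big)|_{X^-}. \]
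We push its $j$--th power forward first to $W\times_{\bP^1}G$, using the projection formula, and then to $W$, using base change along the flat morphism $W\to\bP^1$. Since $g_*\omega_G^j\cong\cO(-3j)$ for $j\leq m$, the result is
\begin{equation}\label{onW}
\big(H\boxtimes\cO(2)\boxtimes\cO(-2)\big)^j|_W.
\end{equation}

On $W$, the expression $\Phi_0/t_0=\Phi_1/t_1$ is a regular section of $H\boxtimes\cO(1)\boxtimes\cO(-1)$. Let $E$ be its divisor. Then \eqref{onW} is $H^{-j}\otimes\cO_W(2jE)$. Each fiber $W_y$ is the blow-up of $\bP^r$ along a linear subspace of codimension two, and $E_y$ is the exceptional divisor. So $H^0(W_y,\cO(2jE_y))$ is spanned by the tautological section, and the direct image of $\cO_W(2jE)$ on $Y$ is $\cO_Y$.

We conclude that the direct image of $\omega^j_{X^-/Y}$ is $H^{-j}$. The same computation over a point of $Y$ shows that the fibers have $P_j=1$. Their dimension depends only on $p$ and $\ell$, and $\ell$ was chosen in terms of $p$, $m$ and $d$.
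\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $f\colon X\to Y$ be as in Theorem \ref{B}, with $Y$ smooth. The fibers of $f$ have $b_1=0$, so every morphism from $X$ to an abelian variety contracts them and factors through $f$. Thus $\alb_X=\alb_Y\circ f$. For (a), take $L=\omega_Y^{-1}$, so that $f_*\omega_X^j\cong\cO_Y$ for $j\leq m$. For (b), take $Y=A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
When $Y$ is a smooth curve, the variety in Theorem \ref{B} has a dimension $n_1\geq2$ which depends only on $p$ and $m$. Let $C$ be an ordinary curve of genus $n_1$; a general curve of any genus is ordinary (\cite{Kob75}). Apply Theorem \ref{B} with $L=\omega_C^{-1}$. We obtain a smooth projective $n_1$--fold $X_1$ with $P_1=\dots=P_m=1$, whose Albanese morphism is the smooth morphism $X_1\to C$ followed by the embedding of $C$ in its Jacobian. Hence $b_1(X_1)=2n_1$, and $\alb_{X_1}$ is not surjective.

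For $n\geq n_1$, take the product of $X_1$ with an ordinary abelian variety of dimension $n-n_1$. The non--uniruled examples are obtained in the same way from Theorem \ref{D}, which is proved below. In that case too, a morphism to an abelian variety contracts the general fiber, and so factors through $C$.
\end{proof}

\section{Examples which are not uniruled}

The fibers of $X^-\to Y$ are uniruled because of the $\bP^{r-1}$--bundle $W\to Y\times\bP^1$. We now run the construction with $r=1$. The two linear forms then become dependent over finitely many points, which creates mild singularities.

\begin{proof}[Proof of Theorem \ref{D}]
Let $\lambda=N-2$, a positive even integer, and let $g\colon G\to\bP^1$ be given by Proposition \ref{negative}. Write $L=L_0^2$. For a line bundle $J$ of large degree, $H'=L_0\otimes J^{\lambda/2}$ and $H=H'\otimes J$ are very ample, and
\[ H'^N\otimes H^{-\lambda}\cong L. \]
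As before, we can take a fiber product with the pullback of $M_1$ by a morphism $C\to\bP^1$ defined by $H'$. By Lemma \ref{MB}, it is therefore enough to prove the theorem for the line bundle $H^{-\lambda}$.

Choose $s_0,s_1\in H^0(C,H)$ with reduced and disjoint zero divisors, and let $C^\circ=\{s_0s_1\neq0\}$. Define
\[ W=\{t_0s_1z_1=t_1s_0z_0\}\subseteq C\times\bP^1_z\times\bP^1_t. \]
This is the blow-up of $C\times\bP^1_z$ along the reduced finite scheme $s_0z_0=s_1z_1=0$. Its exceptional divisor $E$ has class $H\boxtimes\cO(1)\boxtimes\cO(-1)$. The morphism $t=(s_1/s_0)(z_1/z_0)\colon W\to\bP^1_t$ is smooth except at the points $s_1=z_1=0$ and $s_0=z_0=0$. At these points $t$, respectively $1/t$, is the product of two local coordinates.

Let $V=W\times_{\bP^1_t}G$. It is smooth away from these points. Over them, it is \'etale locally a hypersurface $\{w_1w_2=t^{\pm1}\}$ in $\bA^2\times G$. By Lemma \ref{canonical}, $V$ has canonical Gorenstein singularities. Since the fibers of $g$ over $0$ and $\infty$ have normal crossings support, $V$ is toroidal with boundary the preimage of $\{0,\infty\}$. Let $V'\to V$ be a resolution as in Theorem \ref{resolution}, and set
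\[ X=V'\times_{\bP^1_z}M_1. \]
This is a smooth projective variety, of dimension depending only on $p$ and $m$.

Let $0\leq j\leq m$. As $V$ is canonical, the direct image of $\omega_{V'}^j$ is $\omega_V^j$. We have $\omega_{W/C}\cong(H\boxtimes\cO(-1)\boxtimes\cO(-1))|_W$ and $g_*\omega^j_{G/\bP^1}\cong\cO(-j\lambda)$. By flat base change and the projection formula, the direct image of $\omega_{X/C}^j$ on $W$ is
\[ \big(H\boxtimes\cO(N-1)\boxtimes\cO(-1-\lambda)\big)^j|_W\cong H^{-j\lambda}\otimes\cO_W\big(j(\lambda+1)E\big), \]
where we used $N-1=\lambda+1$. Since $E$ is exceptional over $C\times\bP^1_z$, the direct image on $C$ is $H^{-j\lambda}$.

It remains to describe the general fiber. Over $C^\circ$, the projection $W\to C\times\bP^1_t$ is an isomorphism, so $V$ restricts to $C^\circ\times G$, with boundary pulled back from $G$. A log blow-up is \'etale locally toric, so $V'$ is \'etale locally a product with $C^\circ$ there. Its fibers over $C^\circ$ are thus smooth and birational to $G$. The corresponding fibers of $X$ are obtained from them by pulling back $M_1$. By Proposition \ref{negative} and Lemma \ref{MB}, they are smooth, are not uniruled and have $b_1=0$.
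\end{proof}

\begin{thebibliography}{CEKZ21}

\bibitem[Bau25]{Bau25} J.~Baudin. Effective characterization of ordinary abelian varieties, and beyond. arXiv preprint, October 2025.

\bibitem[BM26]{BM26} J.~Baudin and G.~Martin. Enriques' characterization of Abelian surfaces in positive characteristic. arXiv:2605.20010, 2026.

\bibitem[CEKZ21]{CEKZ21} P.~Cascini, S.~Ejiri, J.~Koll\'ar and L.~Zhang. Subadditivity of Kodaira dimension does not hold in positive characteristic. \emph{Comment. Math. Helv.}, 96, 2021.

\bibitem[CH01]{CH01} J.~A. Chen and C.~D. Hacon. Characterization of abelian varieties. \emph{Invent. Math.}, 143:435--447, 2001.

\bibitem[Fer19]{Fer19} E.~Ferrari. An Enriques classification theorem for surfaces in positive characteristic. \emph{Manuscripta Math.}, 160:173--185, 2019.

\bibitem[Fil18]{Fil18} S.~Filipazzi. Generic vanishing fails for surfaces in positive characteristic. \emph{Boll. Unione Mat. Ital.}, 11:179--189, 2018.

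\bibitem[Fuj78]{Fuj78} T.~Fujita. On K\"ahler fiber spaces over curves. \emph{J. Math. Soc. Japan}, 30:779--794, 1978.

\bibitem[GZZ22]{GZZ22} Y.~Gu, L.~Zhang and Y.~Zhang. Counterexamples to Fujita's conjecture on surfaces in positive characteristic. \emph{Adv. Math.}, 400, 2022.

\bibitem[HK15]{HK15} C.~D. Hacon and S.~J. Kov\'acs. Generic vanishing fails for singular varieties and in characteristic $p>0$. In \emph{Recent advances in algebraic geometry}, pages 240--253. Cambridge Univ. Press, 2015.

\bibitem[HP16]{HP16} C.~D. Hacon and Zs.~Patakfalvi. Generic vanishing in characteristic $p>0$ and the characterization of ordinary abelian varieties. \emph{Amer. J. Math.}, 138:963--998, 2016.

\bibitem[HPZ19]{HPZ19} C.~D. Hacon, Zs.~Patakfalvi and L.~Zhang. Birational characterization of Abelian varieties and ordinary Abelian varieties in characteristic $p>0$. \emph{Duke Math. J.}, 168:1723--1736, 2019.

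\bibitem[Jia11]{Jia11} Z.~Jiang. An effective version of a theorem of Kawamata on the Albanese map. \emph{Commun. Contemp. Math.}, 13:509--532, 2011.

\bibitem[Kaw81]{Kaw81} Y.~Kawamata. Characterization of abelian varieties. \emph{Compositio Math.}, 43:253--276, 1981.

\bibitem[Kob75]{Kob75} N.~Koblitz. $p$-adic variation of the zeta-function over families of varieties defined over finite fields. \emph{Compositio Math.}, 31:119--218, 1975.

\bibitem[MB81]{MB81} L.~Moret-Bailly. Familles de courbes et de vari\'et\'es ab\'eliennes sur $\bP^1$, II. Exemples. \emph{Ast\'erisque}, 86, 1981.

\bibitem[MS03]{MS03} S.~Mori and N.~Saito. Fano threefolds with wild conic bundle structures. \emph{Proc. Japan Acad. Ser. A Math. Sci.}, 79:111--114, 2003.

\bibitem[Niz06]{Niz06} W.~Nizio\l. Toric singularities: log-blow-ups and global resolutions. \emph{J. Algebraic Geom.}, 15:1--29, 2006.

\bibitem[Pat14]{Pat14} Zs.~Patakfalvi. Semi-positivity in positive characteristics. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 47:991--1025, 2014.

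\bibitem[PZ21]{PZ21} Zs.~Patakfalvi and M.~Zdanowicz. Ordinary varieties with trivial canonical bundle are not uniruled. \emph{Math. Ann.}, 380:1767--1799, 2021.

\bibitem[Ray78]{Ray78} M.~Raynaud. Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$. In \emph{C.~P. Ramanujam, a tribute}, pages 273--278. Springer, 1978.

\bibitem[RS22]{RS22} D.~R\"ossler and S.~Schr\"oer. Moret-Bailly families and non-liftable schemes. \emph{Algebr. Geom.}, 9, 2022.

\bibitem[Vie83]{Vie83} E.~Viehweg. Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces. In \emph{Algebraic varieties and analytic varieties}, Adv. Stud. Pure Math. 1, pages 329--353, 1983.

\end{thebibliography}

\end{document}
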